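# A sharp Fermi golden rule for rigid charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the charge distributions for which a rigid charge coupled to the Maxwell field always relaxes to uniform motion. Every finite energy solution converges, in the energy norm, to a soliton plus a free wave, unless the Fourier transform of the distribution vanishes at all positive multiples of one frequency. In that case there are self-sustained circular orbits for all small masses. This replaces the Wiener condition of Komech and Spohn by a necessary and sufficient one. We also prove a resolution theorem for any number of charges.

## 1. Introduction and statement of results

Accelerated charges are expected to radiate and therefore to settle down. The standard setting for this question is the Abraham model, in which rigid extended charges are coupled to the Maxwell field. Its history is described in the book by Spohn [Sp].

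The mechanism is that of the Fermi golden rule. Lee–Zworski [LZ] use a flux identity to write the decay rate of a state on a quantum graph as a sum, over the leads, of squared couplings to generalized eigenfunctions. For moving charges the channels are plane waves, and the coupling is given by (2.3) below. It vanishes at the zeros of the Fourier transform of the charge distribution. We decide when a motion can hide in these closed channels.

Let $\rho\in C_c^\infty(\mathbb R^3;\mathbb R)$ be radial, not identically zero, and supported in $|x|\le R$. Put
$$
\rho_1(s)=\int_{\mathbb R^2}\rho(s,y)\,dy,\qquad \hat\rho(\lambda)=\int e^{-i\lambda s}\rho_1(s)\,ds,\qquad \Lambda=\{\lambda\in\mathbb R:\hat\rho(\lambda)=0\}.
$$
The Fourier transform of $\rho$ is $\hat\rho(|\xi|)$. For $N$ particles with charges $e_j\ne0$ and masses $m_j>0$, the equations are
$$
\begin{gathered}
\partial_tF+i\operatorname{curl}F=-\sum_j e_j\rho(x-q_j)\dot q_j,\qquad \operatorname{div}F=\sum_je_j\rho(x-q_j),\qquad F=E+iB,\\
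\frac d{dt}(m_j\gamma_j\dot q_j)=e_j\int\rho(x-q_j)(E+\dot q_j\times B)\,dx,\qquad \gamma_j=(1-|\dot q_j|^2)^{-1/2}.
\end{gathered}\tag{1.1}
$$
Finite energy solutions, those with $F\in C(\mathbb R;L^2)$, exist globally. They conserve the energy $\sum m_j\gamma_j+\frac12\|F\|^2$ and the momentum $\sum m_j\gamma_j\dot q_j+\int E\times B$; see [KS], [BDD], [Sp]. Norms without a subscript are $L^2$ norms.

A *free wave* is $U(t)F_+$, where $U(t)=e^{-it\operatorname{curl}}$ and $F_+\in L^2$ is divergence free. For $N=1$ and $|v|<1$, the *soliton* is the solution $q=vt$, $F=eF_v(x-vt)$, where
$$
F_v=E_v+iv\times E_v,\qquad \widehat E_v(\xi)=-i\,\frac{\xi-(\xi\cdot v)v}{|\xi|^2-(\xi\cdot v)^2}\,\hat\rho(|\xi|).\tag{1.2}
$$

The known results concern $N=1$. Komech–Spohn [KS], following work with Kunze on a scalar field [KSK], proved that $\ddot q\to0$ under the *Wiener condition* $\Lambda=\emptyset$, for initial fields with pointwise decay. Under the same condition Imaikin–Komech–Mauser [IKM] proved local convergence to a soliton. Imaikin–Komech–Spohn obtained asymptotics in the energy norm for small charge, where the Wiener condition is not needed [IKS1], and near the solitons, under the Wiener condition and further hypotheses [IKS2]. See [KKo] for a survey, and [Ku] for a spinning charge with a fixed centre. To our knowledge, it has been open what happens for a charge of arbitrary size when $\hat\rho$ has zeros.

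Some condition is needed. Schott [Sc] found that a spherical shell can move periodically without radiating, and Bohm–Weinstein [BW] and Goedecke [G] discussed such motions and self-oscillations for other distributions. Our first theorem shows that Schott's mechanism is the only obstruction.

**Theorem 1.** *Let $N=1$, and consider the condition*
$$
\text{there is no }\nu>0\text{ such that }\{\nu,2\nu,3\nu,\dots\}\subset\Lambda.\tag{1.3}
$$

*(i) Suppose that (1.3) holds. For every charge $e$, every mass $m$ and every finite energy solution, there exist $|v_+|<1$ and a free wave such that, as $t\to\infty$,*
$$
\ddot q(t)\to0,\qquad \dot q(t)\to v_+,\qquad \|F(t)-eF_{v_+}(\cdot-q(t))-U(t)F_+\|\to0.
$$

*(ii) Suppose that (1.3) fails. For all sufficiently small $m/e^2$ there is a time-periodic finite energy solution in which the charge moves on a circle with nonzero speed.*

The proof is given in §3. It rests on a statement about prescribed motions, proved in §2.

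With several charges there is a new difficulty, even under the Wiener condition: their radiation can cancel. We know of no earlier relaxation theorem for general solutions with $N\geq2$.

**Theorem 2.** *Suppose that $\Lambda$ contains no infinite arithmetic progression, and let $N$, $e_j$, $m_j$ be arbitrary. For every finite energy solution there is a free wave such that*
$$
\mathcal D(t):=\sum_j|\ddot q_j(t)|+\Big\|F(t)-\sum_je_jF_{\dot q_j(t)}(\cdot-q_j(t))-U(t)F_+\Big\|
$$
*satisfies $T^{-1}\int_0^T\mathcal D(t)\,dt\to0$ as $T\to\infty$. Moreover, $\mathcal D(t)\to0$ as $t\to\infty$ in each of the following cases:*

*(a) no two disjoint nonempty sets of particles, all of one sign, have the same total charge;*

*(b) as $t\to\infty$, each distance $|q_j-q_k|$ either stays bounded or tends to infinity.*

Condition (a) excludes only finitely many hyperplanes in the space of charges, and it holds for two charges of opposite sign. Case (b) covers every system that stays bound. For such a system $\ddot q_j\to0$ implies $\dot q_j-\dot q_k\to0$. Thus the internal motion of a classical atom dies out, whatever the number of electrons.

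**Example.** Consider the Fréchet space of all radial $\rho$ supported in $|x|\le R$. The Wiener condition holds only on a nowhere dense subset. The hypothesis of Theorem 2, and hence (1.3), holds on a residual subset.

*Proof.* A change of sign of $\hat\rho$ is an open condition. If $\hat\rho$ has no zeros, subtract $C\lambda\hat\rho(\lambda)\chi(|x|)\sin(\lambda|x|)$ from $\rho$, where $0\le\chi\in C_c^\infty((0,R))$, $\chi\not\equiv0$, and $C$ is large. For large $\lambda$ this reverses the sign at $\lambda$, and the perturbation tends to $0$ as $\lambda\to\infty$. This proves the first claim.

For the second, consider the closed set of $\rho$ such that $\hat\rho$ vanishes at $\alpha,\alpha+\beta,\alpha+2\beta$ for some $\alpha,\beta\in[1/n,n]$. By compactness there is a finite dimensional space $V$ on which these three evaluations are always independent. Within a translate of $V$, our set lies in the projection of a manifold of dimension $\dim V-1$. Hence it has empty interior. ∎

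**Remarks.** 1. For $N\ge2$ we do not prove that the velocities converge. Nor do we prove that $\mathcal D(t)\to0$ when both (a) and (b) fail. The example at the end of §4 shows the difficulty.

2. For $N=1$, the proof that $\mathcal D(t)\to0$ uses Newton's equation only through the boundedness of $\|F(t)\|$ and the bounds (2.1). It therefore applies when a smooth confining potential is added, as in [KS], and then gives $\dot q\to0$.

3. The use of the finiteness of the radiated energy goes back to [KSK] and [KS]. The study of the time spectrum of limit trajectories is in the spirit of [KK]. The main new steps are a unique continuation around the trajectories, which leads to a tiling problem on the line, and the algebraicity of radiationless motions of several charges.

## 2. A Fermi golden rule for prescribed motions

A *cluster* is a finite family of charges $e_j\neq0$ and smooth curves $q_j:\mathbb R\to\mathbb R^3$ such that
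$$
|\dot q_j|\le\bar v<1,\qquad |q_j^{(n)}|\le C_n\quad(n\ge2).\tag{2.1}
$$
No equation of motion is imposed in this section.

For $\omega\in S^2$ put $\theta_j(t,\omega)=t-\omega\cdot q_j(t)$, and let $\tau_j(\cdot,\omega)$ be the inverse of $\theta_j(\cdot,\omega)$. The orthogonal projection of $\mathbb C^3$ onto the eigenspace of $i\omega\times$ with eigenvalue $1$ is
$$
\pi_\omega v=\tfrac12\big(v-(\omega\cdot v)\omega+i\omega\times v\big).
$$
For real $v$, $\pi_\omega v=0$ exactly when $v$ is parallel to $\omega$. Define
$$
a_j(t,\omega)=\frac{\pi_\omega\dot q_j(t)}{1-\omega\cdot\dot q_j(t)},\qquad A_j(\theta,\omega)=a_j(\tau_j(\theta,\omega),\omega),\qquad A=\sum_je_jA_j.\tag{2.2}
$$
Both $A$ and $\partial_\theta A$ are bounded.

We will see in §3 that the emitted wave is $\rho_1*\partial_\theta A$, with convolution in $\theta$. Its Fourier transform is the distribution
$$
i\lambda\,\hat\rho(\lambda)\sum_je_j\int e^{-i\lambda(t-\omega\cdot q_j(t))}\,\pi_\omega\dot q_j(t)\,dt,\tag{2.3}
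$$
the coupling of the current to a plane wave. We call the cluster *radiationless* if $\rho_1*\partial_\theta A=0$.

Differentiating (2.2) gives
$$
\partial_\theta A_j=(1-\omega\cdot\dot q_j)^{-3}\,\pi_\omega\big((1-\omega\cdot\dot q_j)\ddot q_j+(\omega\cdot\ddot q_j)\dot q_j\big).
$$
This vanishes exactly when $\ddot q_j$ is parallel to $\omega-\dot q_j$. A line meets $S^2$ at most twice. By compactness, for any three distinct directions $\omega_1,\omega_2,\omega_3$,
$$
|\ddot q_j(t)|\le C\sum_{i=1}^3\big|\partial_\theta A_j(\theta_j(t,\omega_i),\omega_i)\big|.\tag{2.4}
$$

**Theorem 3.** *Suppose that a radiationless cluster has $\partial_\theta A\not\equiv0$. Then $\Lambda$ contains an infinite arithmetic progression. If the cluster consists of one charge, then (1.3) fails.*

We first show that distant charges decouple. Write $\langle y\rangle=1+|y|$.

**Lemma 2.1.** *Let $\psi\in C^\infty(\mathbb R\times S^2)$ be supported in $|\theta|\le L$, and let $|\dot q|\le\bar v$. Then, with $C=C(L,\bar v)$,*
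$$
\Big|\int_{S^2}\psi(s-\omega\cdot y,\omega)\,d\omega\Big|\le\frac{C\|\psi\|_{C^0}}{\langle y\rangle},\qquad
\int_{\mathbb R}\Big|\int_{S^2}\partial_\theta\psi(s-\omega\cdot q(s),\omega)\,d\omega\Big|\,ds\le\frac{C\|\psi\|_{C^2}}{\langle q(0)\rangle}.
$$

*Proof.* The first integrand is supported in a band of area at most $4\pi L/|y|$, which gives the first bound.

For the second, put $d=|q(0)|$ and $y=q(s)$. The inner integral vanishes unless $|s|\le|y|+L$. This forces $|s|\le C\langle d\rangle$ and $|y|\ge(d-L)/2$. In particular we may assume that $d$ is large.

Let $\bar\psi(\theta,c)$ be the integral of $\psi$ in the angle along the circle $\omega\cdot y=c|y|$. The divergence theorem on a cap gives $|\partial_c\bar\psi|\le C\|\psi\|_{C^2}$. The inner integral equals
$$
-\frac1{|y|}\Big[\bar\psi(s-c|y|,c)\Big]_{c=-1}^{c=1}+\frac1{|y|}\int_{-1}^1(\partial_c\bar\psi)(s-c|y|,c)\,dc.
$$
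The first term is $O(1/d)$. It is supported where $|s\pm|q(s)||\le L$, a set of measure at most $4L/(1-\bar v)$. The second term is $O(1/d^2)$, and $s$ ranges over an interval of length $O(d)$. ∎

Take a sequence of clusters $(q_j^n)$ with fixed charges and fixed constants in (2.1). Along a subsequence, each $q^n_j$ either converges in $C^\infty_{\rm loc}$ or satisfies $|q_j^n(0)|\to\infty$. The curves of the first kind give the *limit* of the sequence, which is a possibly empty cluster. Since
$$
\int\psi\,\partial_\theta A_j\,d\theta=-\int\partial_\theta\psi(\theta_j(t,\omega),\omega)\,\pi_\omega\dot q_j(t)\,dt,
$$
Lemma 2.1 shows that the curves of the second kind do not contribute to the distributional limit of $\partial_\theta A^n$. If $A^\infty$ belongs to the limit cluster, then
$$
\partial_\theta A^n\to\partial_\theta A^\infty\quad\text{weak-}*\text{ in }L^\infty(\mathbb R\times S^2).\tag{2.5}
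$$

By the spectrum of a bounded function $g$ on $\mathbb R$ we mean $\operatorname{supp}\hat g$. Near an isolated point $\lambda$ of the spectrum, $\hat g=2\pi b_\lambda\delta_\lambda$, where $b_\lambda$ is the mean value of $ge^{-i\lambda t}$. Since $\hat\rho$ is entire of exponential type, $\Lambda$ has $O(K)$ points in $[-K,K]$ for $K\geq1$.

We use three classical results.

- **Holmgren–John** [J]. Let $\mathcal O\subset\mathbb R^3$ be a neighbourhood of a segment $[x_0,x_1]$. Suppose that $u$ solves the wave equation in $(-T,T)\times\mathcal O$ and vanishes for $x$ near $x_0$. Then $u$ vanishes near $(t,x_1)$ for $|t|<T-|x_1-x_0|$.
- **Cohen–Rosenthal** [C], [R]. Let $\kappa:\mathbb R\to\mathbb C$ take finitely many values and have locally finite support. Suppose that $\kappa$ is the Fourier transform of a finite measure on the Bohr compactification of $\mathbb R$. Then each set $\{\kappa=c\}$, $c\ne0$, differs by a finite set from a finite union of sets $\alpha+\beta\mathbb Z$.
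- **Skolem–Mahler–Lech** [Le]. For a finite sum $s(l)=\sum_ic_iz_i^l$, with $z_i\in\mathbb C\setminus\{0\}$ and $l\in\mathbb Z$, there is $b\ge1$ such that on each residue class modulo $b$, $s$ vanishes either identically or only finitely often.

*Proof of Theorem 3.* **Step 1: reduction to bounded trajectories.** The spectrum of $A(\cdot,\omega)$ lies in $\Lambda\cup\{0\}$, and for some $\omega$ it contains a point $\lambda\ne0$. Choose a Schwartz function $\varphi$ such that $\hat\varphi$ equals $1$ near $\lambda$ and has small support. Then
$$
\varphi*\partial_\theta A=c(\omega)e^{i\lambda\theta},\qquad c\ \text{continuous},\quad c\not\equiv0.
$$
Among the radiationless clusters with $\varphi*\partial_\theta A\not\equiv0$, take one with the fewest particles.

We claim that its trajectories are bounded. Suppose that $|q_j(s_n)|\to\infty$ for some $j$, and take a limit of the time translates by $s_n$. It has fewer particles, and by (2.5) it is radiationless. Its coefficient is a limit of $e^{i\lambda s_n}c$, so it is not zero. This contradicts minimality.

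**Step 2: unique continuation.** For this bounded cluster let
$$
\varrho=\sum_je_j\delta_{q_j(t)},\qquad \mathbf j=\sum_je_j\dot q_j(t)\delta_{q_j(t)}
$$
be the charge and current of the corresponding *point* charges. We claim that
$$
\rho_1'*_t\varrho=0.\tag{2.6}
$$

Let $F^{\rm ret}$ be their Liénard–Wiechert field, the retarded solution of
$$
(\partial_t^2-\Delta)F^{\rm ret}=S:=-\nabla\varrho-\partial_t\mathbf j+i\operatorname{curl}\mathbf j.
$$
Its singularities are $O(|x-q_j(t)|^{-2})$, so it is locally integrable, and $\operatorname{div}F^{\rm ret}=\varrho$. Put $G=\rho_1*_tF^{\rm ret}$.

Let $\hat\chi\in C_c^\infty(\mathbb R\setminus\{0\})$. After convolution in time with $\chi*\rho_1$, the measures $\varrho$ and $\mathbf j$ are entire in $t$, bounded on horizontal strips, and supported in a fixed ball. For $y$ in that ball, the functions $r-|r\omega-y|$ and $r/|r\omega-y|$ are holomorphic in $1/r$ near $0$. The retarded integral therefore has a convergent expansion, as in [Wi]:
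$$
(\chi*_tG)(\theta+r,r\omega)=\sum_{n\ge0}G_n(\theta,\omega)\,r^{-n-1},\qquad r>R_1.
$$
Here $R_1$ does not depend on $\chi$, and each $G_n(\cdot,\omega)$ has spectrum in $\operatorname{supp}\hat\chi$.

Integration by parts and conservation of charge give $\int S(\theta+\omega\cdot y,y)\,dy=-2\partial_\theta A$. Hence
$$
G_0=-(2\pi)^{-1}\chi*\rho_1*\partial_\theta A=0.
$$
The wave equation gives $2n\,\partial_\theta G_n=-(n(n-1)+\Delta_\omega)G_{n-1}$. Since $0\notin\operatorname{supp}\hat\chi$, all $G_n$ vanish by induction. Thus for $|x|>R_1$ the bounded function $G(\cdot,x)$ has spectrum in $\{0\}$, and so $\partial_tG=0$ there.

Fix $T$ and let $\Gamma=\bigcup_jq_j([-T-R,T+R])$. Then $\partial_tG$ solves the wave equation in $(-T,T)\times(\mathbb R^3\setminus\Gamma)$. The compact set $\Gamma$ has finite length, so almost every ray from a point $x\notin\Gamma$ misses it. By the Holmgren–John theorem, $\partial_tG=0$ for $x\notin\Gamma$ and $|t|<T-2R_1-1$.

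As $T$ is arbitrary, the locally integrable function $\partial_tG=\rho_1'*_tF^{\rm ret}$ vanishes almost everywhere. Taking the divergence gives (2.6).

**Step 3: a step function with sparse spectrum.** The measure $\varrho$ does depend on time. Otherwise $\sum e_j\dot q_j\cdot\nabla h(q_j)=0$ for all smooth $h$, so that $\mathbf j=0$ and $A=0$. Hence there are a unit vector $\xi$ and an open interval $I$ such that, for $c\in I$, the function
$$
g_c(t)=\sum_je_j\mathbf 1_{\{\xi\cdot q_j(t)>c\}}
$$
is not almost everywhere constant. By (2.6) and dominated convergence, $\rho_1'*g_c=0$. So $g_c$ has spectrum in $\Lambda\cup\{0\}$.

The rest of this step follows an argument of Meyer [M], as applied to tilings by Kolountzakis–Lagarias [KL].

Let $n_c(T)$ count the pairs $(j,t)$ with $|t|\le T$ and $\xi\cdot q_j(t)=c$. By the area formula, $\int n_c(T)\,dc\le CT$. Fatou's lemma gives
$$
\liminf_{T\to\infty}n_c(T)/T<\infty\quad\text{for almost every }c.\tag{2.7}
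$$
Fix such a $c\in I$. The jump function $\kappa(t)=g_c(t+)-g_c(t-)$ has locally finite support and takes finitely many values. By (2.7) and integration by parts, the coefficients $b_\lambda$ of $g_c$ satisfy $|\lambda b_\lambda|\le C$.

For $\phi\in C_c^\infty(\mathbb R)$ with $\phi(0)=1$,
$$
\sum_s\kappa(s)\,\phi(K(t-s))=\sum_{\lambda\in\Lambda}i\lambda b_\lambda\,K^{-1}\hat\phi(\lambda/K)\,e^{i\lambda t}.
$$
As $K\to\infty$ the left side tends to $\kappa(t)$ for every $t$. The coefficients on the right stay bounded in $\ell^1$, because the counting function of $\Lambda$ grows at most linearly. By weak-$*$ compactness, $\kappa$ is the Fourier transform of a finite measure on the Bohr compactification.

Apply the Cohen–Rosenthal theorem and group commensurable progressions together. This gives
$$
g_c'=\mu_0+\mu_1+\dots+\mu_p.
$$
Here $\mu_0$ has finite support, and $\mu_1,\dots,\mu_p$ are nonzero periodic measures with locally finite supports and pairwise incommensurable periods $L_i$. The continuous function $\hat\mu_0$ vanishes off a locally finite set. Hence $\mu_0=0$ and $p\ge1$.

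The Fourier coefficients
$$
s_i(l)=\int_{[0,L_i)}e^{-2\pi ilt/L_i}\,d\mu_i(t)
$$
are finite exponential sums, and none is identically zero. The lattices $2\pi\mathbb Z/L_i$ meet only at $0$. Therefore
$$
l\ne0,\quad s_i(l)\ne0\quad\Longrightarrow\quad 2\pi l/L_i\in\Lambda.\tag{2.8}
$$
Take a modulus $b$ for which the Skolem–Mahler–Lech theorem holds for all the $s_i$. On some residue class, $s_1$ vanishes only finitely often. By (2.8), $\Lambda$ contains an infinite arithmetic progression.

**Step 4: one charge.** In this case the cluster chosen in Step 1 also has one charge, and we may take $e=1$. We claim that the mean value of $g_c$ is strictly decreasing on $I$. Indeed, for $c<c'$ in $I$, the function $g_c-g_{c'}$ is nonnegative, is not almost everywhere zero, and has locally finite spectrum. If its mean were zero, all its coefficients $b_\lambda$ would vanish, which is impossible.

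So we can choose $c$ in (2.7) for which the mean of $g_c$ is irrational. Suppose that every $s_i$ vanishes on $b\mathbb Z$. Then $M_i*\mu_i=0$, where
$$
M_i=b^{-1}\sum_{l=0}^{b-1}\delta_{lL_i/b}.
$$
It follows that $M_1*\dots*M_p*g_c$ is almost everywhere constant. This function takes only rational values and has the same mean as $g_c$, a contradiction.

Hence some $s_i$ vanishes only finitely often on $b\mathbb Z$. By (2.8), condition (1.3) fails, with $\nu$ a large multiple of $2\pi b/L_i$. ∎

## 3. Proof of Theorem 1

The two propositions of this section hold for every $N$ and every $\rho$.

Fix a finite energy solution. Conservation of energy bounds $\|F(t)\|$ and gives $|\dot q_j|\le\bar v<1$. All spatial derivatives of $\rho*F$ are bounded, so repeated differentiation of (1.1) gives (2.1). The trajectories therefore form a cluster. A *limit cluster* of the solution is a limit, in the sense of §2, of the clusters
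$$
q_j^n(t)=q_j(t_n+t)-q_i(t_n),\qquad i\text{ fixed},\quad t_n\to\infty.\tag{3.1}
$$

We use the Lax–Phillips translation representation [LP]. For $F\in L^2(\mathbb R^3;\mathbb C^3)$, define $\mathsf TF(s,\omega)$ by its Fourier transform in $s$:
$$
\widehat{\mathsf TF}(\lambda,\omega)=i\lambda\,\pi_\omega\hat F(\lambda\omega),\qquad\lambda\in\mathbb R,\ \omega\in S^2.
$$
Note that $\pi_\omega+\pi_{-\omega}$ is the projection onto $\omega^\perp$. By Plancherel's theorem, $\mathsf T/2\pi$ is unitary from the divergence free fields onto $\{h\in L^2(\mathbb R\times S^2):\pi_\omega h=h\}$. It turns $i\operatorname{curl}$ into $\partial_s$. Also
$$
\mathsf T(\rho v)=\rho_1'(s)\,\pi_\omega v,\qquad \mathsf TF_v=-\rho_1(s)\,\frac{\pi_\omega v}{1-\omega\cdot v},
$$
where the second identity follows from $(-v\cdot\nabla+i\operatorname{curl})F_v=-\rho v$.

Put
$$
Z(t)=F(t)-\sum_je_jF_{\dot q_j(t)}(\cdot-q_j(t)),\qquad z_t(\theta,\omega)=\mathsf T\big(U(-t)Z(t)\big)(-\theta,\omega).
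$$
The field $Z(t)$ is divergence free and bounded in $L^2$. By the formulas above,
$$
z_t(\theta)=(\mathsf TF(t))(t-\theta)+\sum_je_j\rho_1(\theta-\theta_j(t))\,a_j(t).
$$
By (1.1), the $t$-derivative of the first term is $\sum e_j\rho_1'(\theta-\theta_j)\pi_\omega\dot q_j$. This cancels the terms in which the derivative falls on $\rho_1$. Thus
$$
z_t=z_0+\sum_je_j\int_0^t\rho_1(\theta-\theta_j(s,\omega))\,\dot a_j(s,\omega)\,ds.\tag{3.2}
$$

**Proposition 3.1.** *As $t\to\infty$, $U(-t)Z(t)$ converges weakly to a divergence free field $F_+$. Moreover,*
$$
\int_{S^2}\int_0^\infty|\rho_1*\partial_\theta A|^2\,d\theta\,d\omega<\infty,\tag{3.3}
$$
*and every limit cluster is radiationless.*

*Proof.* We have $\theta_j(s,\omega)\ge(1-\bar v)s-C$ for $s\ge0$. So on any set $\{\theta\le\theta_0\}$ the function $z_t$ is eventually independent of $t$. Since $\|z_t\|$ is bounded, $z_t$ converges weakly to some $z_\infty\in L^2$, and this defines $F_+$.

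For large $\theta$, (3.2) gives $z_\infty-z_0=\rho_1*\partial_\theta A$. This proves (3.3).

For the clusters (3.1) we have $A^n(\theta,\omega)=A(\theta+\theta_i(t_n,\omega),\omega)$. By (3.3), $\rho_1*\partial_\theta A^n\to0$ in $L^2_{\rm loc}$. The last claim now follows from (2.5). ∎

To obtain strong convergence we pair the future part of (3.2) with its past part, as in the double Duhamel argument of [T].

**Proposition 3.2.** *Let $\mathfrak m(t)=\sup_{L>0}L^{-1}\int_t^{t+L}\sum_j|\ddot q_j(s)|\,ds$. Then*
$$
\|Z(t)-U(t)F_+\|^2\le C\,\mathfrak m(t)+o(1),\qquad t\to\infty.
$$

*Proof.* By weak convergence,
$$
\|z_\infty-z_t\|^2=-\langle z_\infty-z_t,\,z_t-z_0\rangle+o(1).
$$
In the first factor we use (3.2). In the second, which has compact support, we integrate by parts:
$$
z_t-z_0=\sum_ke_k\Big(\big[\rho_1(\theta-\theta_k(s'))a_k(s')\big]_{s'=0}^{s'=t}+\int_0^t\rho_1'(\theta-\theta_k(s'))\,\pi_\omega\dot q_k(s')\,ds'\Big).
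$$
For large $t$, the term at $s'=0$ and $z_\infty-z_t$ have disjoint supports. Put $\sigma=\rho_1*\rho_1$. The pairing is then $\sum_{j,k}e_je_k\int_t^\infty I_{jk}(s)\,ds$, where
$$
\begin{aligned}
I_{jk}(s)={}&\int_{S^2}\sigma(\theta_k(t)-\theta_j(s))\,\dot a_j(s)\cdot\overline{a_k(t)}\,d\omega\\
&-\int_0^t\!\int_{S^2}\sigma'(\theta_k(s')-\theta_j(s))\,\dot a_j(s)\cdot\dot q_k(s')\,d\omega\,ds'.
\end{aligned}
$$
Let $d(s)=|q_j(s)-q_k(s)|$. Apply Lemma 2.1 with the origin moved to $(s,q_j(s))$. The two terms are bounded, respectively, by
$$
\frac{C|\ddot q_j(s)|}{\langle q_k(t)-q_j(s)\rangle}\qquad\text{and}\qquad\frac{C|\ddot q_j(s)|}{\langle d(s)\rangle}.
$$

The second term vanishes unless $s-s'\le|q_k(s')-q_j(s)|+2R$ for some $s'\le t$. The first vanishes unless this holds with $s'=t$. The inequality implies
$$
(1-\bar v)(s-t)\le\min(d(t),d(s))+2R.
$$
We also have $d(t)\le d(s)+2(s-t)$ and $d(t)\le|q_k(t)-q_j(s)|+(s-t)$. So on the support of each term, its denominator is at least $c\langle d(t)\rangle$, and $s\le t+C\langle d(t)\rangle$. Hence
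$$
\int_t^\infty|I_{jk}(s)|\,ds\le\frac C{\langle d(t)\rangle}\int_t^{t+C\langle d(t)\rangle}|\ddot q_j(s)|\,ds\le C\,\mathfrak m(t).\qquad∎
$$

*Proof of Theorem 1(i).* By Proposition 3.1 and Theorem 3, every limit cluster has $\partial_\theta A=0$. By (2.4) its acceleration vanishes. Thus $\ddot q(t)\to0$, and Proposition 3.2 gives
$$
F(t)=eF_{\dot q(t)}(\cdot-q(t))+U(t)F_++o(1)\quad\text{in }L^2.\tag{3.4}
$$

Free waves with data in $\operatorname{curl}C_c^\infty$ decay uniformly. By density, $(U(t)F_+)(\cdot+q(t))\rightharpoonup0$. The set $\{F_v:|v|\le\bar v\}$ is compact in $L^2$. So when (3.4) is inserted into the conserved momentum, the cross terms tend to $0$. The momentum of the free wave is constant. Therefore $\mathcal P(\dot q(t))$ converges, where
$$
\mathcal P(v)=\frac{mv}{\sqrt{1-|v|^2}}+e^2\int E_v\times(v\times E_v)\,dx.
$$
By (1.2) and axial symmetry,
$$
\mathcal P(v)=\Big(\frac m{\sqrt{1-|v|^2}}+\frac{e^2}{(2\pi)^3}\int\frac{(\xi_1^2+\xi_2^2)\,\hat\rho(|\xi|)^2}{(|\xi|^2-|v|^2\xi_3^2)^2}\,d\xi\Big)\,v.
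$$
The factor in brackets is positive and increases with $|v|$, so $\mathcal P$ is injective. Hence $\dot q(t)$ converges, and (3.4) gives the result. ∎

*Proof of Theorem 1(ii).* Suppose that $\hat\rho$ vanishes at all positive multiples of $\nu$. For $\Omega=l\nu$ with $l$ large, and $\frac14\le\beta\le\frac12$, consider
$$
q(t)=\beta\,\Omega^{-1}(\cos\Omega t,\sin\Omega t,0).
$$
Then $A$ has period $2\pi/\Omega$ in $\theta$, so $\rho_1*\partial_\theta A=0$. Consequently
$$
z_t=e\int_{-\infty}^t\rho_1(\theta-\theta_1(s))\,\dot a_1(s)\,ds
$$
is supported in $|\theta-\theta_1(t)|\le R$ and belongs to $L^2$. Reversing the derivation of (3.2), we obtain a periodic finite energy solution $F$ of the two field equations in (1.1).

This solution is unique, because a periodic free wave is zero. It therefore shares the rotation and reflection symmetries of the motion. By reflection, the Lorentz force on the charge has no component along $\mathbf n=(0,0,1)$. The field energy is constant, so the force does no work. Thus the force equals $-e^2k\,q(t)$, for a constant $k=k(\beta,\Omega)$ which is continuous in $\beta$.

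To compute $k$, introduce the polarization and magnetization
$$
P=e\,q\int_0^1\rho(x-uq)\,du,\qquad M=e\,(q\times\dot q)\int_0^1u\,\rho(x-uq)\,du.
$$
They satisfy $e\rho(x-q)=e\rho-\operatorname{div}P$ and $e\rho(x-q)\dot q=\partial_tP+\operatorname{curl}M$. Hence $F'=F-eF_0+P$ is periodic and divergence free, and
$$
(\partial_t+i\operatorname{curl})F'=\operatorname{curl}(iP-M).
$$
Apply Duhamel's formula starting from the times $t-2\pi n/\Omega$, and let $n\to\infty$. The free term tends weakly to $0$. By Huygens' principle,
$$
F'(t)=\int_0^{2R+2}U(s)\operatorname{curl}(iP-M)(t-s)\,ds\qquad\text{on }|x|\le R+1.
$$

In every $C^n$ norm in $x$,
$$
P=e\rho\,q+O(\Omega^{-2}),\qquad M=M_0+O(\Omega^{-2}),\qquad M_0=\frac{e\beta^2}{2\Omega}\,\rho\,\mathbf n.
$$
One integration by parts in $s$ shows that the oscillating term $e\rho q$ contributes $O(\Omega^{-2})$ to $F'$. Since $U(s)\operatorname{curl}=i\partial_sU(s)$, the term $M_0$ contributes $iM_0^\perp$, where $\perp$ denotes the divergence free part. On $|x|\le R+1$ we obtain
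$$
E=eE_0-e\rho\,q+O(\Omega^{-2}),\qquad B=M_0^\perp+O(\Omega^{-2}).
$$

By radial symmetry,
$$
(\rho*E_0)(q)=\tfrac13\|\rho\|^2q+O(\Omega^{-2}),\qquad \int\rho\,(\rho\mathbf n)^\perp dx=\tfrac23\|\rho\|^2\mathbf n.
$$
Also $\dot q\times\mathbf n=\Omega q$. The force is therefore $e^2\|\rho\|^2(\frac13-1+\frac13\beta^2)\,q+O(\Omega^{-2})$, that is,
$$
k=\tfrac13(2-\beta^2)\|\rho\|^2+O(\Omega^{-1}).
$$

Newton's equation holds exactly when
$$
m/e^2=\Omega^{-2}\sqrt{1-\beta^2}\;k(\beta,\Omega).
$$
As $\beta$ varies, the right side covers an interval $[c_1l^{-2},c_2l^{-2}]$, with $0<c_1<c_2$ independent of large $l$. Consecutive intervals overlap, so they cover all small values of $m/e^2$. ∎

**Example.** Let $\eta$ be a distribution satisfying the Wiener condition. If $\rho$ is the convolution of $\eta$ with the uniform measure on the unit sphere, then $\Lambda=\pi\mathbb Z\setminus\{0\}$ and part (ii) applies.

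For the solid unit ball, $\Lambda=\{\lambda\neq0:\tan\lambda=\lambda\}$. These points approach the set $\pi(\mathbb Z+\frac12)$ at infinity without meeting it, which no arithmetic progression can do. So part (i) and Theorem 2 apply, although $\hat\rho$ has infinitely many zeros.

## 4. Proof of Theorem 2

By Proposition 3.1 and Theorem 3, every limit cluster satisfies $\partial_\theta A=0$. Newton's equations give
$$
\Big|\frac{m_j}{e_j}\ddot q_j-\frac{m_k}{e_k}\ddot q_k\Big|\le C\big(|q_j-q_k|+|\dot q_j-\dot q_k|\big),\tag{4.1}
$$
and this inequality passes to limit clusters.

**Proposition 4.1.** *Suppose that a cluster satisfies $\partial_\theta A=0$ and (4.1). Then $\ddot q_j(t)\to0$ as $t\to\infty$, for all $j$. If the charges satisfy (a), or if all the distances $|q_j-q_k|$ are bounded on $\mathbb R$, then $\ddot q_j\equiv0$.*

Fix $\omega\in S^2$, complete it to an orthonormal basis $\omega',\omega'',\omega$, and put
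$$
\zeta=\omega'+i\omega'',\qquad w_j(\theta)=\zeta\cdot q_j(\tau_j(\theta,\omega)),\qquad p_n(\theta)=\sum_je_jw_j(\theta)^n.
$$
Then $w_j=O(\langle\theta\rangle)$ and $|w_j''|=\sqrt2\,|\partial_\theta A_j|$. The next lemma adapts to null hyperplanes an argument used for the converse of Abel's theorem; compare Wood [Wo].

**Lemma 4.2.** *If $\partial_\theta A=0$, then $p_n$ is a polynomial of degree at most $n$, for every $n\geq0$.*

*Proof.* The functions $x_j(\theta,\eta)=q_j(\tau_j(\theta,\eta))$ are defined and smooth for all $\eta\in\mathbb R^3$ with $\bar v|\eta|<1$. Let $X=\partial_\theta^2\sum e_jx_j$. On the unit sphere $\pi_\eta X=\partial_\theta A=0$, so the real vector $X$ is parallel to $\eta$ there. Hence
$$
(\zeta\times\eta)\cdot X=(|\eta|^2-1)\,Y
$$
with $Y$ smooth.

Let $D=\zeta\cdot\partial_\eta$. We have
$$
D(\zeta\times\eta)=0,\qquad D|\eta|^2=2\zeta\cdot\eta,\qquad D^2|\eta|^2=0.
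$$
At $\eta=\omega$ we have $\zeta\cdot\eta=0$ and $\zeta\times\eta=\pm i\zeta$. Applying $D^{n-1}$, with $n\ge1$, we find that $D^{n-1}(\zeta\cdot X)=0$ at $\eta=\omega$.

Differentiating $\tau_j-\eta\cdot q_j(\tau_j)=\theta$ shows that $w=\zeta\cdot x_j$ satisfies $Dw=w\,\partial_\theta w$. By induction, $D^{n-1}w=\partial_\theta^{n-1}(w^n)/n$. Therefore $\partial_\theta^{n+1}p_n=0$. ∎

*Proof of Proposition 4.1.* **Step 1: coinciding charges.** We first show that for all but countably many $\omega$, the following holds for almost every $\theta$:
$$
w_j''(\theta)\ne0,\quad w_k(\theta)=w_j(\theta)\quad\Longrightarrow\quad e_je_k>0.\tag{4.2}
$$
If $w_k(\theta)=w_j(\theta)$, then the points $(\tau_j,q_j(\tau_j))$ and $(\tau_k,q_k(\tau_k))$ differ by a multiple of $(1,\omega)$.

Suppose that the multiple is not zero. Then $\omega$ is one of the two directions in which the light cone of $(\tau_j,q_j(\tau_j))$ meets the $k$th trajectory. These directions are measurable functions of $\tau_j$, so only countably many values are taken on sets of positive measure. We exclude those values of $\omega$.

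If the multiple is zero, then $q_j=q_k$ at time $\tau_j$. Except at the countably many isolated zeros of $q_j-q_k$, the first two derivatives agree as well. Since $\ddot q_j\ne0$, (4.1) gives $m_j/e_j=m_k/e_k$. This proves (4.2).

Fix such an $\omega$. By (2.4), it suffices to prove the assertions with $w_j''$ in place of $\ddot q_j$.

**Step 2: algebraicity.** The $p_n(\theta)$ are the moments of the signed measure $\mu_\theta=\sum e_j\delta_{w_j(\theta)}$ on $\mathbb C$. Let $d$ be the largest number of atoms of any $\mu_\theta$. If $d=0$, then $w_j''\equiv0$ by (4.2). So let $d\ge1$, and consider the polynomial
$$
H(\theta)=\det\big(p_{a+b}(\theta)\big)_{0\le a,b<d}.
$$
It vanishes when $\mu_\theta$ has fewer than $d$ atoms. When there are $d$ atoms $u_a$, with weights $\epsilon_a$,
$$
H=\prod_a\epsilon_a\prod_{a<b}(u_a-u_b)^2\ne0.\tag{4.3}
$$

In that case the coefficients of $\Pi(\theta,u)=\prod_a(u-u_a)$ are determined by the linear equations $\int u^n\,\Pi\,d\mu_\theta=0$, $0\le n<d$. By Cramer's rule they are polynomials in $\theta$ divided by $H$. On each interval free of zeros of $H$, the $u_a$ are therefore distinct analytic branches of algebraic functions. They satisfy $u_a=O(\langle\theta\rangle)$.

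By (4.2) and continuity, $w_j$ is a root of $\Pi$ wherever $Hw_j''\ne0$. It then coincides locally with one of the $u_a$. Thus
$$
|w_j''|\le\max_a|u_a''|\qquad\text{wherever }H\ne0.\tag{4.4}
$$
The Puiseux expansion at infinity gives $u_a''=O(1/\theta)$. This proves the first assertion. For the second, it is enough to show that all the $u_a$ are affine.

**Step 3: bounded distances.** If the $|q_j-q_k|$ are bounded, then so are $\tau_j-\tau_k$ and $w_j-w_k$. By (4.3), $H$ is bounded, hence constant. So $\Pi$ has polynomial coefficients.

The average $\bar u=d^{-1}\sum u_a$ is then a polynomial of at most linear growth, so it is affine. The coefficients of $\Pi(\theta,u+\bar u(\theta))$ are bounded polynomials in $\theta$, hence constants. Thus each $u_a-\bar u$ is constant.

**Step 4: condition (a).** Work on an interval free of zeros of $H$. Integrating $u^n\Pi(\theta,u)/\big((u-u_a)\,\partial_u\Pi(\theta,u_a)\big)$ against $\mu_\theta$ gives
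$$
\epsilon_au_a^n=\sum_{l<d}c_l(\theta,u_a)\,p_{n+l}(\theta),\qquad n\ge0.\tag{4.5}
$$
Here the $c_l$ are rational functions that do not depend on $a$ or $n$.

The case $n=0$ shows that $\epsilon_a$ is continuous. It takes finitely many values, so it is constant. That case of (4.5) is then an algebraic relation for $u_a$ over $\mathbb C(\theta)$. It follows that conjugate roots of $\Pi$ have equal weights.

Suppose that $u_a$ is not affine and has a conjugate $u_b$ with $b\ne a$. Then $u_b$ is not affine either. For almost every $\theta$, every $w_k$ with $w_k(\theta)=u_a(\theta)$ satisfies $w_k''(\theta)=u_a''(\theta)\ne0$, and the same holds for $u_b$. By (4.2), each of the two disjoint sets
$$
\{k:w_k(\theta)=u_a(\theta)\},\qquad\{k:w_k(\theta)=u_b(\theta)\}
$$
consists of charges of one sign. Their total charges are $\epsilon_a=\epsilon_b$, which contradicts (a).

So a root $u_a$ that is not affine must be a rational function. By (4.5), the orders of the poles of $u_a^n$ are bounded independently of $n$. Hence $u_a$ is a polynomial. It is a root of $\Pi$ for all large real $\theta$, so it has at most linear growth, and is affine after all. ∎

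*Proof of Theorem 2.* In case (a), every limit cluster inherits the condition on the charges. In case (b), two particles of a limit cluster do not separate in the original solution, so their distance is bounded. In both cases Proposition 4.1 shows that all limit clusters move uniformly. Hence $\ddot q_j\to0$, and $\mathcal D(t)\to0$ by Proposition 3.2.

In general, we claim that
$$
\frac1T\int_0^T|\ddot q_i(t)|\,dt\to0\qquad\text{for every }i.\tag{4.6}
$$
Suppose instead that this average is at least $2\varepsilon>0$ along a sequence $T_n\to\infty$. Let $t_n$ minimize
$$
\Phi(t)=\int_0^t(|\ddot q_i(s)|-\varepsilon)\,ds
$$
on $[\sqrt{T_n},T_n]$. Then $\Phi(T_n)-\Phi(t_n)\ge\varepsilon T_n-C\sqrt{T_n}$, so $T_n-t_n\to\infty$. A limit cluster of (3.1) therefore satisfies $\int_0^L|\ddot q_i|\ge\varepsilon L$ for all $L>0$. This contradicts the first assertion of Proposition 4.1, and (4.6) follows.

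Fix $\varepsilon>0$ and let $0\le t\le T$. By (4.6), for large $T$ the averages with $L\ge T$ in the definition of $\mathfrak m(t)$ are smaller than $\varepsilon$. The Hardy–Littlewood maximal inequality handles the others:
$$
\big|\{t\in[0,T]:\mathfrak m(t)>\varepsilon\}\big|\le\frac C\varepsilon\int_0^{2T}\sum_j|\ddot q_j|\,dt=o(T).
$$
Since $\mathcal D$ is bounded, Proposition 3.2 and (4.6) give $T^{-1}\int_0^T\mathcal D\,dt\to0$. ∎

**Example.** The second assertion of Proposition 4.1 needs its hypotheses. Take two equal charges with
$$
q_\pm(t)=\pm\sqrt{1+v^2t^2}\,\mathbf n,\qquad 0<v<1.
$$
Put $c=\omega\cdot\mathbf n$. The positions $x\mathbf n$ at which the trajectories cross the hyperplane $t-\omega\cdot q=\theta$ are given by the two roots of $x^2=1+v^2(\theta+cx)^2$. The sum of the roots is linear in $\theta$, so $\partial_\theta A=0$. This accelerated cluster is radiationless for every $\rho$. To remove (a) and (b) from Theorem 2, one would have to show that a solution of (1.1) cannot approach such collisions infinitely often.

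## References

[BDD] G. Bauer, D.-A. Deckert and D. Dürr, *Maxwell–Lorentz dynamics of rigid charges*, Comm. PDE 38 (2013).

[BW] D. Bohm and M. Weinstein, *The self-oscillations of a charged particle*, Phys. Rev. 74 (1948).

[C] P. J. Cohen, *On a conjecture of Littlewood and idempotent measures*, Amer. J. Math. 82 (1960).

[G] G. H. Goedecke, *Classically radiationless motions and possible implications for quantum theory*, Phys. Rev. 135 (1964).

[IKM] V. Imaikin, A. Komech and N. Mauser, *Soliton-type asymptotics for the coupled Maxwell–Lorentz equations*, Ann. Henri Poincaré 5 (2004).

[IKS1] V. Imaikin, A. Komech and H. Spohn, *Soliton-type asymptotics and scattering for a charge coupled to the Maxwell field*, Russ. J. Math. Phys. 9 (2002).

[IKS2] V. Imaikin, A. Komech and H. Spohn, *Scattering asymptotics for a charged particle coupled to the Maxwell field*, J. Math. Phys. 52 (2011).

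[J] F. John, *On linear partial differential equations with analytic coefficients. Unique continuation of data*, Comm. Pure Appl. Math. 2 (1949).

[KK] A. I. Komech and A. A. Komech, *Global attractor for a nonlinear oscillator coupled to the Klein–Gordon field*, arXiv:math/0609013.

[KKo] A. Komech and E. Kopylova, *Attractors of Hamilton nonlinear partial differential equations*, arXiv:1907.06998.

[KL] M. Kolountzakis and J. Lagarias, *Structure of tilings of the line by a function*, Duke Math. J. 82 (1996).

[KS] A. Komech and H. Spohn, *Long-time asymptotics for the coupled Maxwell–Lorentz equations*, Comm. PDE 25 (2000).

[KSK] A. Komech, H. Spohn and M. Kunze, *Long-time asymptotics for a classical particle interacting with a scalar wave field*, Comm. PDE 22 (1997).

[Ku] M. Kunze, *On the absence of radiationless motion for a rotating classical charge*, Adv. Math. 223 (2010).

[Le] C. Lech, *A note on recurring series*, Ark. Mat. 2 (1953).

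[LP] P. Lax and R. Phillips, *Scattering Theory*, Academic Press, 1967.

[LZ] M. Lee and M. Zworski, *A Fermi golden rule for quantum graphs*, arXiv:1602.04866.

[M] Y. Meyer, *Nombres de Pisot, nombres de Salem et analyse harmonique*, Lecture Notes in Math. 117, Springer, 1970.

[R] H. P. Rosenthal, *Projections onto translation-invariant subspaces of $L^p(G)$*, Mem. Amer. Math. Soc. 63 (1966).

[Sc] G. A. Schott, *The electromagnetic field of a moving uniformly and rigidly electrified sphere and its radiationless orbits*, Phil. Mag. 15 (1933).

[Sp] H. Spohn, *Dynamics of Charged Particles and Their Radiation Field*, Cambridge University Press, 2004.

[T] T. Tao, *A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations*, Dyn. PDE 4 (2007).

[Wi] C. H. Wilcox, *A generalization of theorems of Rellich and Atkinson*, Proc. Amer. Math. Soc. 7 (1956).

[Wo] J. A. Wood, *A simple criterion for local hypersurfaces to be algebraic*, Duke Math. J. 51 (1984).
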